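\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\gbar}{\overline{\mathfrak{g}}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{GO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
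\newtheorem*{MainConj}{Conjecture}

\title[Real absolute Hodge classes on hyper-K\"ahler varieties]{Twistor Conjugation and the Real Absolute Hodge Conjecture for Hyper-K\"ahler Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne conjectured that Hodge classes are absolute Hodge. We prove a version with real coefficients for all powers of a hyper-K\"ahler variety with $b_2\geq4$, of any deformation type: every Hodge class is a real combination of de Rham classes whose conjugates are all real combinations of Hodge classes. We also show that each such deformation type has a totally real field of moduli, and that conjugate hyper-K\"ahler varieties have the same real homotopy type. The proof approximates a twistor path by algebraic families and then applies Galois descent, using the Mumford--Tate theorem of Tang--Zou and Ito--Zou. Deligne's conjecture with rational coefficients is not proved.
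\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a smooth projective complex variety. We regard its space of Hodge classes
\[
\Hdg^j(Y)\subseteq \rH^{2j}(Y,\QQ(j))
\]
as a subspace of the algebraic de Rham cohomology $\rH^{2j}_{\dR}(Y)$. An automorphism $\sigma$ of $\CC$ produces a conjugate variety $\sigma Y$ and a $\sigma$-semilinear bijection $\alpha\mapsto\sigma\alpha$ on de Rham cohomology. The following is the de Rham part of Deligne's conjecture on absolute Hodge classes \cite{Del82}.

\begin{MainConj}
If $\alpha\in\Hdg^j(Y)$, then $\sigma\alpha\in\Hdg^j(\sigma Y)$ for every $\sigma\in\Aut(\CC)$.
\end{MainConj}

A class with this property will be called \emph{absolute Hodge}.

\subsection{The abelian case and the defect}
Deligne proved the conjecture for abelian varieties \cite{Del82}, and it follows for varieties with abelian motive. Andr\'e showed that the degree-two motive of a hyper-K\"ahler variety with $b_2\geq4$ is abelian \cite{And96}. For the four known deformation types the whole motive is abelian, by Soldatenkov \cite{Sol22} and Floccari--Fu--Zhang \cite{FFZ21}. Their proofs deform the variety to an explicit model.

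No model is available for an arbitrary deformation type. The difference between total cohomology and degree two is then governed by the group $\bC$ of graded algebra automorphisms that act trivially on $\rH^2$. This group contains the defect group of \cite{FFZ21}. Tang--Zou \cite{TZ26} showed that its intersection with the $\ell$-adic monodromy group has unipotent identity component, and Ito--Zou \cite{IZ26} showed that this component is trivial. The result is the Mumford--Tate conjecture in all degrees.

These results are $\ell$-adic. They do not describe the position of the Betti lattice inside de Rham cohomology, which is the subject of this paper.

\subsection{Hyper-K\"ahler varieties and real absolute Hodge classes}
A \emph{hyper-K\"ahler manifold} is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are spanned by a symplectic form. A \emph{hyper-K\"ahler variety} is a projective one. Conjugates of hyper-K\"ahler varieties are hyper-K\"ahler, by the Beauville--Bogomolov decomposition.

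\begin{definition}
A class $\alpha\in\rH^{2j}_{\dR}(Y)$ is \emph{real absolute Hodge} if
\[
\sigma\alpha\in\Hdg^j(\sigma Y)\otimes_\QQ\RR\qquad\text{for every }\sigma\in\Aut(\CC).
\]
\end{definition}

Deligne's conjecture implies that these classes span $\Hdg^j(Y)\otimes\RR$. We call this consequence the \emph{real absolute Hodge conjecture}. It is not formal, since most automorphisms of $\CC$ do not commute with complex conjugation.

\begin{mainthm}\label{A}
Let $X$ be a complex hyper-K\"ahler variety with $b_2(X)\geq4$. For all $m$ and $j$, the space $\Hdg^j(X^m)\otimes\RR$ has a basis of real absolute Hodge classes. If $X$ is defined over $\Qbar$, these classes lie in $\rH^{2j}_{\dR}(X^m/\Qbar)$.
\end{mainthm}

This falls short of Deligne's conjecture, because we do not show that the basis can be chosen rational. Nor do we prove that the motive of $X$ is abelian. For the known deformation types the theorem follows from \cite{Sol22,FFZ21}. What is new is that the deformation type is unrestricted.

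\subsection{Conjugation in a family}
Deformation equivalence of hyper-K\"ahler manifolds allows nonalgebraic families. It is nevertheless compatible with conjugation.

\begin{mainthm}\label{B}
The rule $X\mapsto\sigma X$ defines an action of $\Aut(\CC)$ on deformation types of hyper-K\"ahler manifolds with $b_2\geq4$. The stabilizer of each type is $\Aut(\CC/F)$ for a totally real number field $F$.
\end{mainthm}

In each dimension there are finitely many types with $b_2\geq5$ \cite[Corollary~1.3]{EM26}. They are therefore permuted through the Galois group of a single totally real number field.

\subsection{Applications}

\subsubsection{Topology of conjugate varieties}
Serre found conjugate varieties that are not homeomorphic \cite{Ser64}, and Charles found conjugate varieties with different real cohomology algebras \cite{Cha09}. The second phenomenon does not occur for hyper-K\"ahler varieties, even when $b_2=3$.

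\begin{mainthm}\label{C}
Let $X$ be a complex hyper-K\"ahler variety with an ample class $h$, and let $\sigma\in\Aut(\CC)$.
\begin{enumerate}
\item There is an isomorphism of graded algebras $\rH^\bullet(X,\RR)\cong\rH^\bullet(\sigma X,\RR)$ that preserves Hodge structures and Chern classes and takes $h$ to the conjugate ample class.
\item The rational cohomology algebras of $X$ and $\sigma X$ become isomorphic over a totally real number field.
\end{enumerate}
\end{mainthm}

By formality \cite{DGMS75}, $X$ and $\sigma X$ have the same real homotopy type.

\subsubsection{Periods of Hodge classes}
Over $\Qbar$, Deligne's conjecture predicts that Hodge classes have algebraic de Rham coordinates. One element of a compact group accounts for any failure of this prediction.

\begin{mainthm}\label{D}
Let $X$ be a hyper-K\"ahler variety over $\Qbar\subset\CC$ with $b_2(X)\geq4$. There is an element $u$ of the compact group $\bC(\RR)$ such that
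\[
u\bigl(\Hdg^j(X^m)\bigr)\subseteq\rH^{2j}_{\dR}(X^m/\Qbar)\qquad\text{for all }m,j.
\]
\end{mainthm}

\subsection{Strategy of proof}

\subsubsection{From Hodge classes to canonical classes}
As in \cite{FFZ21,TZ26}, the Looijenga--Lunts--Verbitsky (LLV) algebra separates degree two from the remaining cohomology. By Andr\'e's theorem, it suffices to treat the invariants of the reduced LLV algebra. We call them canonical classes.

\subsubsection{From a twistor path to algebraic families}
A twistor line joins $X$ to its complex conjugate without changing the underlying smooth manifold. We approximate a path on this line by a chain of polarized families. Chains of algebraic families also appear in \cite{Sol22,FFZ21}; here the chain must realize a prescribed parallel transport operator. Deligne's Principle~B lets us conjugate the chain by any automorphism of $\CC$.

\subsubsection{Descent}
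Each conjugate of $X$ now gives a semilinear involution on the de Rham space of canonical classes. We verify the relations among these involutions in $\ell$-adic cohomology, where each acts by a sign. The Mumford--Tate theorem then reduces the search for common fixed vectors to finite Galois descent.

\subsection*{Outline}
Section~\ref{s:conj} recalls conjugation, and Section~\ref{s:LLV} introduces canonical classes. Section~\ref{s:transport} constructs the algebraic chains. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s:main}, and Theorems~\ref{C} and~\ref{D} in Section~\ref{s:app}.

\subsection*{Notation}
We write $c\in\Aut(\CC)$ for complex conjugation and $\QQ^{\mathrm{tr}}$ for the field of totally real algebraic numbers. We put $\QQ(j)=(2\pi i)^j\QQ$ and fix a prime $\ell$.

\section{Conjugate varieties and their realizations}\label{s:conj}

\subsection{Conjugation maps}
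For $\sigma\in\Aut(\CC)$, base change gives bijections
\[
\sigma\colon\rH^k_{\dR}(Y)\longrightarrow\rH^k_{\dR}(\sigma Y),
\qquad
\sigma\colon\rH^k(Y,\QQ_\ell(j))\longrightarrow\rH^k(\sigma Y,\QQ_\ell(j)).
\]
The first is $\sigma$-semilinear and the second is linear. They commute with cup products, pullbacks and Gysin maps. In families they preserve horizontal algebraic sections and global sections of $\ell$-adic local systems, respectively. See \cite[\S\S1--2]{Del82}.

If $Y(\CC)=(M,J)$, then $(cY)(\CC)$ is canonically $(M,-J)$. We use the following standard description; see \cite[\S\S0.2 and~1.4]{Del79}.

\begin{lemma}\label{l:c}
Under this identification, $c$ acts on de Rham cohomology by conjugating the coefficients of $\rH^k(M,\CC)$. It acts on $\rH^k(M,\QQ_\ell(j))$ by $(-1)^j$.
\end{lemma}

\subsection{Real absolute Hodge classes}
Absolute Hodge classes are real absolute Hodge. The latter are stable under cup products, pullbacks and Gysin maps.

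\begin{lemma}\label{l:tr}
Suppose that $\Hdg^j(Y)\otimes\RR$ has a basis $\alpha_1,\dots,\alpha_r$ of real absolute Hodge classes. Then the set of all real absolute Hodge classes of degree $2j$ is $\bigoplus_k\QQ^{\mathrm{tr}}\alpha_k$. If $Y$ is defined over $\Qbar$, this set lies in $\rH^{2j}_{\dR}(Y/\Qbar)$.
\end{lemma}

\begin{proof}
For each $\sigma$, the classes $\sigma\alpha_k$ lie in $\Hdg^j(\sigma Y)\otimes\RR$ and are linearly independent over $\CC$. Thus $\sum a_k\alpha_k$ is real absolute Hodge exactly when every $\sigma(a_k)$ is real, that is, when $a_k\in\QQ^{\mathrm{tr}}$ for all $k$.

If $Y$ is defined over $\Qbar$, then $\Aut(\CC/\Qbar)$ permutes this countable set of classes. A transcendental number has uncountable orbit under this group. Hence the coordinates of these classes in a basis of $\rH^{2j}_{\dR}(Y/\Qbar)$ are algebraic.
\end{proof}

\section{LLV representations and canonical classes}\label{s:LLV}

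\subsection{The reduced LLV algebra}
Let $X$ be a hyper-K\"ahler variety of dimension $2n$, with Beauville--Bogomolov--Fujiki form $q$. The LLV algebra is generated by the Lefschetz $\mathfrak{sl}_2$-triples of the degree-two classes satisfying hard Lefschetz. Let $\gbar$ be the derived algebra of its degree-zero part. This construction depends only on the graded cohomology algebra and commutes with extension of the coefficient field.

\begin{theorem}[{\cite{Ver96,LL97}; see also \cite[\S2]{GKLR22}}]\label{t:LLV}
The Lie algebra $\gbar$ acts by derivations and annihilates the Chern classes. Restriction to degree two is an isomorphism $\gbar\cong\mathfrak{so}(\rH^2(X,\QQ),q)$. The operator $W$ acting on $\rH^{a,b}(X)$ by $i(a-b)$ belongs to $\gbar_\RR$.
\end{theorem}

The action integrates to $\Spin(\rH^2,q)$. On $\rH^2$, the path $\exp(tW)$ for $0\leq t\leq\pi$ is one full rotation of a plane. Its lift therefore ends at the nontrivial element of $\ker(\Spin\to\SO)$, and this element acts on $\rH^k$ by $(-1)^k$.

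Let $\bR$ be the connected group generated by the image of $\Spin$ and the automorphisms $w(z)$ that act on $\rH^k$ by $z^k$. Its image in degree two is the identity component $\GO(q)^\circ$ of the similitude group.

Recall that $\bC$ is the group of graded algebra automorphisms acting trivially on $\rH^2$. It normalizes $\gbar$, and hence centralizes it, because $\gbar$ acts faithfully on $\rH^2$. It acts trivially in top degree, since it fixes the top power of an ample class.

\subsection{Canonical classes}
We let $\gbar$ and $\bC$ act diagonally on $\rH^\bullet(X^m)=\rH^\bullet(X)^{\otimes m}$.

\begin{definition}
The space of \emph{canonical classes} is
\[
I^{m,j}(X)=\rH^{2j}(X^m,\QQ(j))^{\gbar}.
\]
When $m$ and $j$ are fixed, we write $I(X)$ for it and put
\[
I_{\dR}(X)=I(X)\otimes\CC,\qquad I_\ell(X)=I(X)\otimes\QQ_\ell.
\]
\end{definition}

Canonical classes are Hodge classes, since $W$ annihilates them. The subspaces $I_{\dR}$ and $I_\ell$ are determined by the corresponding cohomology algebras. They are therefore preserved by conjugation and by parallel transport, and $I_{\dR}(X)$ is defined over any field of definition of $X$.

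\begin{lemma}\label{l:gen}
Put $V=\rH^2(X,\QQ(1))$. The space $\Hdg^j(X^m)$ is spanned by classes $\phi_*\beta$, where $\beta\in V^{\otimes k}$ is a Hodge class and $\phi$ is a canonical class on $X^k\times X^m$.
\end{lemma}

\begin{proof}
The space $T=\rH^{2j}(X^m,\QQ(j))$ has even degree, so it is a representation of $\SO(V)$. Since $V$ is faithful and self-dual, there is an equivariant surjection
\[
\bigoplus_\nu V^{\otimes k_\nu}\longrightarrow T.
\]
It commutes with $W$, so it is a morphism of polarizable Hodge structures of weight zero. It is therefore surjective on Hodge classes. The Poincar\'e pairing is $\gbar$-invariant, so each component of the surjection is induced by a canonical class.
\end{proof}

\subsection{Two arithmetic inputs}

\begin{theorem}[{Andr\'e \cite[\S1.5]{And96}, with \cite{Del82}}]\label{t:Andre}
If $b_2(X)\geq4$, every Hodge class in $\rH^2(X,\QQ(1))^{\otimes k}$ is absolute Hodge.
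\end{theorem}

\begin{theorem}[{Tang--Zou \cite{TZ26}, Ito--Zou \cite{IZ26}}]\label{t:MT}
Let $X$ be a hyper-K\"ahler variety over a number field $K\subset\CC$. Under comparison, the identity component of the $\ell$-adic monodromy group of $\rH^\bullet(X)$ equals the base change of its Mumford--Tate group to $\QQ_\ell$.
\end{theorem}

\begin{cor}\label{c:finite}
In this situation, $\Gal(\Qbar/K)$ acts on $I_\ell(X)$ through a finite quotient.
\end{cor}

\begin{proof}
An ample class spans a copy of $\QQ(-1)$ in $\rH^2(X)$, so Theorem~\ref{t:MT} also matches the actions on Tate twists. The Mumford--Tate group fixes $I(X)$. Hence the connected monodromy group fixes $I_\ell(X)$.
\end{proof}

\section{Algebraic transport}\label{s:transport}

\begin{definition}
Let $X$ and $X'$ be hyper-K\"ahler varieties. An \emph{algebraic transport} $\tau\colon X\rightsquigarrow X'$ is an isomorphism $\rH^\bullet(X,\QQ)\to\rH^\bullet(X',\QQ)$ that is a finite composite of parallel transport operators in smooth projective families over smooth connected complex varieties.
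\end{definition}

\subsection{Conjugating a transport}
The next lemma is a form of Deligne's Principle~B \cite[\S2]{Del82}.

\begin{lemma}\label{l:B}
Fix $m$ and $j$. For every algebraic transport $\tau\colon X\rightsquigarrow X'$ and every $\sigma\in\Aut(\CC)$, there is an algebraic transport $\tau^\sigma\colon\sigma X\rightsquigarrow\sigma X'$ such that
\[
\sigma\circ\tau=\tau^\sigma\circ\sigma
\]
on both $I_{\dR}(X)$ and $I_\ell(X)$.
\end{lemma}

\begin{proof}
It suffices to treat a path from $a$ to $b$ in the base $S$ of one family. The spaces $I(X_s)$ form a polarizable variation of type $(0,0)$ with a monodromy-stable lattice. Its monodromy is therefore finite. After passing to a connected finite \'etale cover and lifting the path, we may assume that this local system is constant.

Every $\alpha\in I_{\dR}(X_a)$ now extends to a global horizontal section, whose value at $b$ is $\tau\alpha$. The section is algebraic, by regularity of the Gauss--Manin connection. Its conjugate is a horizontal section over $\sigma S$, with values $\sigma\alpha$ and $\sigma\tau\alpha$ at $\sigma a$ and $\sigma b$. The same holds for the global $\ell$-adic section extending an element of $I_\ell(X_a)$. We may thus take $\tau^\sigma$ to be transport along any path from $\sigma a$ to $\sigma b$.
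\end{proof}

\subsection{Approximation of K\"ahler paths}
We use the following standard facts about a hyper-K\"ahler manifold $Y$; see \cite[\S1]{Huy99}.
\begin{itemize}
\item The Kuranishi space is smooth, and the Kuranishi family is universal at each nearby point.
\item The period map $s\mapsto[\omega_s]$ is a local isomorphism to the quadric $q=0$.
\item A real class $h$ has type $(1,1)$ on $Y_s$ exactly when $q(\omega_s,h)=0$.
\item Among pairs $(s,h)$ satisfying this equation, the K\"ahler condition is open.
\end{itemize}

\begin{lemma}\label{l:local}
Let $Y$ be a hyper-K\"ahler manifold with $b_2(Y)\geq4$, and let $\kappa$ be a K\"ahler class. There are a polydisc $D$ about the origin of its Kuranishi space and a neighborhood $U$ of $\kappa$ in $\rH^2(Y,\RR)$ with the following properties. Put $D_h=\{s\in D:q(\omega_s,h)=0\}$.
\begin{enumerate}
\item If $h\in U$ and $s\in D_h$, then $h$ is K\"ahler on $Y_s$. The pairs $(s,h)$ with $h$ rational are dense among all such pairs.
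\item If $h,h'\in U$ are rational, $s\in D_h$ and $s'\in D_{h'}$, then transport from $Y_s$ to $Y_{s'}$ inside $D$ is algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h^{1,1}(Y)\geq2$, we can choose a K\"ahler class $\kappa^+$ not proportional to $\kappa$. The functions
\[
z_1(s)=q(\omega_s,\kappa),\qquad z_2(s)=q(\omega_s,\kappa^+)
\]
vanish at the origin and have independent differentials there. Extend them to coordinates, and let $D$ be a small polydisc in these coordinates.

Choose neighborhoods $U$ of $\kappa$ and $U^+$ of $\kappa^+$. If they are small enough, the following hold for all $h\in U$ and $h^+\in U^+$. The sets $D_h$ and $D_{h^+}$ are graphs over $\{z_1=0\}$ and $\{z_2=0\}$, so they are smooth and connected. They intersect each other. The classes $h$ and $h^+$ are K\"ahler along $D_h$ and $D_{h^+}$, respectively. Since the graph $D_h$ depends continuously on $h$, assertion (1) follows.

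For rational $h$, the family over $D_h$ is polarized. It is locally pulled back from the universal family over a Hilbert scheme. That Hilbert scheme is smooth at the points in question, because polarized deformations are unobstructed and a high power of the polarization has no higher cohomology. Subdividing a path, we see that transport inside $D_h$ is algebraic. The same applies to $D_{h^+}$ for rational $h^+$.

Fix a rational $h^+\in U^+$. Join $s$ to $s'$ by a path running first in $D_h$, then in $D_{h^+}$, and finally in $D_{h'}$. Since $D$ is simply connected, this proves (2).
\end{proof}

\begin{prop}\label{p:chain}
Let $X$ and $X'$ be hyper-K\"ahler varieties with $b_2\geq4$. Every parallel transport operator from $X$ to $X'$ through families of hyper-K\"ahler manifolds is an algebraic transport.
\end{prop}

\begin{proof}
Let $Y_t$, for $0\leq t\leq1$, be the fibers along the path. Openness and convexity of the K\"ahler condition give a continuous choice of K\"ahler classes $\kappa_t$, with $\kappa_0$ and $\kappa_1$ rational.

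By compactness, we can divide $[0,1]$ into finitely many intervals on each of which $(Y_t,\kappa_t)$ stays in one neighborhood supplied by Lemma~\ref{l:local}. At each interior division point, universality identifies the two adjacent Kuranishi families near that point. Use part (1) of the lemma to replace the pair there by a nearby pair with rational K\"ahler class, lying in both neighborhoods. This does not change the composite transport. Each step is now algebraic by part (2).
\end{proof}

\subsection{The twistor transport}

\begin{cor}\label{c:twistor}
Let $X$ be a hyper-K\"ahler variety with $b_2(X)\geq4$. There is an algebraic transport $\theta_X\colon cX\rightsquigarrow X$ such that, for all $m$ and $j$:
\begin{enumerate}
\item $\theta_X\circ c$ acts on $I_\ell(X)$ by $(-1)^j$;
\item $(-1)^j\theta_X\circ c$ is the antilinear involution of $I_{\dR}(X)$ with fixed space $I(X)\otimes\RR$.
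\end{enumerate}
\end{cor}

\begin{proof}
Write $X(\CC)=(M,J)$. The twistor sphere of a hyper-K\"ahler metric is a family of complex structures on the fixed manifold $M$, and it contains both $J$ and $-J$. Transport between these two fibers is the identity of $\rH^\bullet(M,\QQ)$. It is algebraic by Proposition~\ref{p:chain}. Both assertions follow from Lemma~\ref{l:c} applied to $X^m$, since $\overline{(2\pi i)^j}=(-1)^j(2\pi i)^j$.
\end{proof}

\section{The real absolute Hodge conjecture for hyper-K\"ahler varieties}\label{s:main}

\subsection{Descent of canonical classes}

\begin{theorem}\label{t:canonical}
Let $X$ be a hyper-K\"ahler variety with $b_2(X)\geq4$. Then $I^{m,j}(X)\otimes\RR$ has a basis of real absolute Hodge classes.
\end{theorem}

\begin{proof}
Fix $m$ and $j$. We look for a $\CC$-basis of $I_{\dR}(X)$ whose members $\alpha$ satisfy
\begin{equation}\label{e:real}
\sigma\alpha\in I(\sigma X)\otimes\RR\qquad\text{for all }\sigma\in\Aut(\CC).
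\end{equation}
By Lemma~\ref{l:B}, algebraic transport preserves \eqref{e:real}. Spreading out $X$ and specializing, we may assume that it has a model over a number field $K\subset\CC$. Enlarge $K$ so that it is Galois over $\QQ$ and contains $i$, and so that $\Gal(\Qbar/K)$ acts trivially on $I_\ell(X)$. The last condition can be met by Corollary~\ref{c:finite}.

\smallskip
\noindent\emph{Step 1: a semilinear action.}
Put $\varepsilon(g)=g(i)/i\in\{\pm1\}$ for $g\in\Aut(\CC)$. Let $\Delta$ be the set of $g$ for which there is an algebraic transport $\tau\colon gX\rightsquigarrow X$ with
\begin{equation}\label{e:normal}
\tau\circ g=\varepsilon(g)^j\qquad\text{on }I_\ell(X).
\end{equation}
Condition \eqref{e:normal} determines the $\QQ$-linear map $\tau\colon I(gX)\to I(X)$, because it determines its extension to $\QQ_\ell$. The $g$-semilinear operator
\[
A_g=\varepsilon(g)^j\,\tau\circ g\colon I_{\dR}(X)\longrightarrow I_{\dR}(X)
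\]
therefore depends only on $g\in\Delta$.

Suppose that $(g,\tau)$ and $(g',\tau')$ satisfy \eqref{e:normal}. In both realizations, Lemma~\ref{l:B} gives
\[
(\tau\circ g)(\tau'\circ g')=\bigl(\tau\circ(\tau')^{g}\bigr)\circ gg',
\qquad
(\tau\circ g)^{-1}=(\tau^{-1})^{g^{-1}}\circ g^{-1}.
\]
The $\ell$-adic identities show that $\Delta$ is a subgroup. The de Rham identities show that $A_{gg'}=A_gA_{g'}$.

\smallskip
\noindent\emph{Step 2: the invariants span.}
If $g\in\Aut(\CC/K)$, then $gX=X$, and \eqref{e:normal} holds with $\tau$ the identity. Thus $\Delta$ contains $\Aut(\CC/K)$, and so $\Delta=\Aut(\CC/F)$ for a subfield $F\subseteq K$.

The subgroup $\Aut(\CC/K)$ acts through the coefficients on
\[
I_{\dR}(X)=I_K\otimes_K\CC,\qquad I_K=I_{\dR}(X)\cap\rH^{2j}_{\dR}(X^m/K).
\]
Its space of invariants is $I_K$. The finite quotient $\Gal(K/F)$ of $\Delta$ acts semilinearly on $I_K$. By Galois descent, $I_K$ has a $K$-basis fixed by every $A_g$.

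\smallskip
\noindent\emph{Step 3: the invariants satisfy \eqref{e:real}.}
Let $\sigma\in\Aut(\CC)$ and put $g=\sigma^{-1}c\sigma$, so that $\varepsilon(g)=-1$. Apply Corollary~\ref{c:twistor} to $\sigma X$. By Lemma~\ref{l:B}, in both realizations,
\[
\sigma^{-1}\circ(\theta_{\sigma X}\circ c)\circ\sigma
=(\theta_{\sigma X})^{\sigma^{-1}}\circ g.
\]
On $I_\ell(X)$ the left side equals $(-1)^j$. Hence $g\in\Delta$, and
\[
A_g=\sigma^{-1}\circ\bigl((-1)^j\theta_{\sigma X}\circ c\bigr)\circ\sigma.
\]
By Corollary~\ref{c:twistor}(2), the equation $A_g\alpha=\alpha$ says precisely that $\sigma\alpha\in I(\sigma X)\otimes\RR$. The basis found in Step~2 therefore satisfies \eqref{e:real}.
\end{proof}

\subsection{Arbitrary Hodge classes}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{l:gen}, it suffices to express each class $\phi_*\beta$ as a real combination of real absolute Hodge classes. Theorem~\ref{t:canonical} gives $\phi=\sum a_k\phi_k$, where $a_k\in\RR$ and each $\phi_k$ is real absolute Hodge. The class $\beta$ is absolute Hodge by Theorem~\ref{t:Andre}. Thus each $(\phi_k)_*\beta$ is real absolute Hodge. The assertion over $\Qbar$ follows from Lemma~\ref{l:tr}.
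\end{proof}

\subsection{Fields of moduli of deformation types}

\begin{proof}[Proof of Theorem~\ref{B}]
Every deformation type contains a projective member, by Lemma~\ref{l:local}(1). Any two projective members are joined by a chain of smooth projective families, by Proposition~\ref{p:chain}. Conjugating the chain shows that the action is well defined.

Each type has a member over a number field $K$, which we may take to be Galois over $\QQ$. Its stabilizer contains $\Aut(\CC/K)$, so it equals $\Aut(\CC/F)$ for some $F\subseteq K$. The twistor sphere shows that $c$ fixes every deformation type. The same is then true of every $\sigma^{-1}c\sigma$. Thus $c$ fixes $\sigma(F)$ pointwise for all $\sigma$, and $F$ is totally real.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Polar decomposition}
Let $h$ be an ample class on $X$, and normalize integration by $\int h^{2n}=1$. The Hodge--Riemann relations give a positive definite symmetric form $B$ on $\rH^\bullet(X,\RR)$. It is constructed from the cup product, the Lefschetz decomposition of $h$, and the Weil operator $\exp(\pi W/2)$. The group $\bC$ preserves all three, so $\bC(\RR)$ is compact.

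The following lemma is the classical polar decomposition, applied to cohomology algebras.

\begin{lemma}\label{l:polar}
Let $(X,h)$ and $(X',h')$ be polarized hyper-K\"ahler varieties, and let
\[
g\colon\rH^\bullet(X,\CC)\longrightarrow\rH^\bullet(X',\CC)
\]
be an isomorphism of graded algebras. Suppose that its degree-two part is an isomorphism of real Hodge structures taking $h$ to $h'$. Then:
\begin{enumerate}
\item $P=\overline g^{\,-1}g$ is diagonalizable with positive eigenvalues, and $P^t\in\bC(\CC)$ for all real $t$;
\item $u=gP^{-1/2}$ is an isomorphism of real graded algebras and of Hodge structures;
\item $u(x)=g(x)$ whenever $x$ and $g(x)$ are both real.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $g$ identifies the reduced LLV algebras. It takes $W$ to $W'$, since it does so in degree two. It therefore takes $B$ to $B'$, and so does $\overline g$. Consequently,
\[
B(Px,\overline y)=B'(gx,\overline{gy}).
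\]
Thus $P$ is positive definite and self-adjoint for the Hermitian form $B(x,\overline y)$.

Since $P$ is a graded algebra automorphism, a product of eigenvectors with eigenvalues $a$ and $b$ lies in the eigenspace of $ab$. Hence every real power $P^t$ is a graded algebra automorphism. It is the identity on $\rH^2$, which proves (1).

We have $\overline P=P^{-1}$ and $\overline g=gP^{-1}$, so $\overline u=gP^{-1}P^{1/2}=u$. The group $\bC$ commutes with $W$, so $u$ preserves Hodge structures. This proves (2). If $x$ and $g(x)$ are real, then $Px=x$, which gives (3).
\end{proof}

\subsection{Cohomology algebras of conjugate varieties}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $X'=\sigma X$, with conjugate ample class $h'$. Let $Z$ be the $\QQ$-scheme of graded algebra isomorphisms $\rH^\bullet(X)\to\rH^\bullet(X')$. Conjugation on $\ell$-adic cohomology gives a point of $Z(\QQ_\ell)$. Thus $Z$ is a torsor under an algebraic group, and in particular it is smooth.

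Let $g\in Z(\CC)$. By the Fujiki relation, its degree-two part is a similitude. The primitive parts of $\rH^2(X,\RR)$ and $\rH^2(X',\RR)$ are polarized real Hodge structures with Hodge numbers $(1,b_2-3,1)$. There is therefore a real Hodge similitude $f$ in degree two with $f(h)=h'$.

We can arrange that $g^{-1}f\in\GO(q)^\circ(\CC)$. If $b_2$ is odd, then $\GO(q)$ is connected. If $b_2$ is even, then $b_2\geq4$, and we may compose $f$ with the reflection in a nonzero real primitive $(1,1)$-class.

Choose $r\in\bR(\CC)$ lifting $g^{-1}f$, and apply Lemma~\ref{l:polar} to $gr$. We obtain a real point $u=grP^{-1/2}$ that preserves Hodge structures and takes $h$ to $h'$. It lies in the connected component of $g$. Hence every geometric component of $Z$ contains a real point.

For (1), take the point $g$ obtained from $\ell$-adic conjugation and an embedding $\QQ_\ell\hookrightarrow\CC$. After composing with a suitable $w(z)$ to account for the Tate twist, we may assume that $g$ preserves the Chern classes and takes $h$ to $h'$. Then $r$ fixes $h$, so it acts on $\rH^2$ as an isometry. Thus $r=w(\zeta)s$, where $\zeta^4=1$ and $s$ comes from $\Spin$. The nonzero rational Chern classes lie in degrees divisible by four, so $r$ fixes them. By Lemma~\ref{l:polar}(3), $u$ preserves them.

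For (2), let $F$ be the field of constants of a connected component of $Z$. Every geometric component has a real point, so $F$ is totally real and the component has a point over each real completion of $F$. Moret-Bailly's theorem \cite{MB89} states that a smooth geometrically connected $F$-variety with this property has a point over a totally real finite extension of $F$.
\end{proof}

\subsection{Periods of Hodge classes}

\begin{proof}[Proof of Theorem~\ref{D}]
Consider the $\Qbar$-scheme of graded algebra isomorphisms
\[
\rH^\bullet(X,\Qbar)\longrightarrow\rH^\bullet_{\dR}(X/\Qbar).
\]
The comparison isomorphism is a complex point of it. Choose a $\Qbar$-point in the same connected component. This gives an element $a$ in the identity component of the group of graded algebra automorphisms of $\rH^\bullet(X,\CC)$ such that
\[
\rH^\bullet_{\dR}(X/\Qbar)=a\bigl(\rH^\bullet(X,\Qbar)\bigr).
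\]
Its degree-two part lies in $\GO(q)^\circ$. We can therefore write $a=g\,w(z)s$, with $g\in\bC(\CC)$ and $s$ in the image of $\Spin$. In top degree, the algebraic de Rham classes are $(2\pi i)^{2n}\rH^{4n}(X,\Qbar)$. Hence $z^2\in2\pi i\,\Qbar^\times$, and for all $m$ and $j$,
\begin{equation}\label{e:periods}
I_{\dR}(X)\cap\rH^{2j}_{\dR}(X^m/\Qbar)=g\bigl(I(X)\otimes\Qbar\bigr).
\end{equation}

By Theorem~\ref{t:canonical} and the last assertion of Theorem~\ref{A}, the left side has a basis in $I(X)\otimes\RR$. It is therefore stable under conjugation with respect to this real structure. Thus $P=\overline g^{\,-1}g$ preserves $I^{m,j}(X)\otimes\Qbar$ for all $m$ and $j$.

The action of $\bC$ on these spaces has finite kernel. Indeed, a reductive linear group is the pointwise stabilizer of its invariant tensors. An element of the kernel therefore lies in the image of $\Spin$, and it acts trivially on $\rH^2$. By noetherianity, finitely many of the spaces already give a representation with finite kernel. The image of $P$ in that representation is defined over $\Qbar$, so $P\in\bC(\Qbar)$. Its positive square root also lies in $\bC(\Qbar)$.

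By Lemma~\ref{l:polar}, $u=gP^{-1/2}$ belongs to $\bC(\RR)$. Equation \eqref{e:periods} shows that $u$ takes every canonical class to a de Rham class defined over $\Qbar$. Finally, let $\phi_*\beta$ be as in Lemma~\ref{l:gen}. Since $u$ preserves the Poincar\'e pairing and fixes $\beta$, we have
\[
u(\phi_*\beta)=(u\phi)_*\beta.
\]
The class $\beta$ is absolute Hodge, so it is defined over $\Qbar$. The same is therefore true of $u(\phi_*\beta)$.
\end{proof}

\end{document}
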